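\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{assum}{Assumption}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vc}{vec}
\DeclareMathOperator{\dv}{div}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{The Efficiency Bound for Panel Regressions with Unrestricted Cross-sectional and Serial Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how precisely the slope of a large panel regression can be estimated when the $NT\times NT$ error covariance matrix is unknown and is restricted only by bounds on its eigenvalues. No sparsity, stationarity or relation between $N$ and $T$ is assumed. The efficiency bound lies between ordinary and generalized least squares (OLS and GLS), and is given by the free Fisher information of the singular values of the errors. We construct a feasible estimator that attains it. When the regressors are uncorrelated over units and time, the estimator is asymptotically minimax, with the exact constant, even against competitors that know the covariance matrix up to rotations of the two axes of the panel. With separably correlated regressors, its confidence intervals remain valid and are asymptotically no longer than those of OLS. For stationary errors without sparsity, and independent regressors, the precision of infeasible GLS is uniformly attainable if and only if $N/T\to0$.

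\medskip\noindent
Keywords: Panel data, efficiency bound, feasible GLS, cross-sectional correlation, serial correlation, free Fisher information
\end{abstract}

\section{Introduction}

A researcher whose panel errors are correlated over units and over time faces an old choice. OLS with a robust standard error (Arellano, 1987; Driscoll and Kraay, 1998) gives up precision. Feasible GLS with a sample covariance matrix (Zellner, 1962; Parks, 1967; Kiefer, 1980) is efficient when one dimension of the panel is small. But it is unreliable when $N$ and $T$ are comparable, and Beck and Katz (1995) advised returning to OLS for that reason.

Later work rescues GLS by giving the covariance matrix $\Omega$ enough structure to be estimated. Hansen (2007) uses autoregressions and known clusters, Avarucci and Zaffaroni (2019) use factors, and Tan, Chiong and Moon (2018) and Hornstein et al.\ (2019) use sparse inverses. Chaudhuri (2026) optimizes over a parametric working model with $T$ fixed. Our starting point is Bai, Choi and Liao (2019), who band and threshold $\Omega$. They match infeasible GLS under stationarity, sparsity, rate conditions that imply $N=o(T^2)$, and a high-level condition. They point out that the last of these requires $N=o(T)$ when errors are skewed.

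These results leave the original question open. If $\Omega$ has no such structure, and so cannot be estimated, how much of the gain from GLS is available? This paper gives an exact answer for random regressors that are independent of the errors.

First, we derive a lower bound for all estimators. It holds even if $\Omega$ is known up to rotations of the unit axis and the time axis. The bound on the asymptotic variance is $(\Phi Q)^{-1}$, where $Q$ is the variance of the regressors and
\begin{equation}\label{formula}
\Phi=\frac{4\pi^2c^2}{3}\int\rho(x)^3\,dx+(1-c)^2\int\frac{d\mu(x)}{x^2}.
\end{equation}
Here the panel is oriented so that $N\le T$, $c=\lim N/T$, $\mu$ is the limiting symmetrized distribution of the singular values of $(u_{it}/\sqrt T)$, and $\rho$ is its density.

Second, we construct an estimator that attains the bound without any knowledge of $\Omega$. With regressors uncorrelated over units and time, it does so for every well-conditioned $\Omega$, every ratio $N/T$, and skewed errors. With separably correlated regressors it does so on average over the rotations.

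Third, we give a standard error that remains valid under almost arbitrary error dependence, including strong factors. No high-level condition is used.

The main difficulty is to show that the lower and upper bounds meet. Averaging over rotations gives a mixture of Gaussian distributions whose score has no closed form, and this score could depend on the fine spacing of the singular values. We show that its singular values are a linear function minus a monotone function of those of the data. Together with integration by parts, this determines the score in the limit.

Several ingredients are borrowed. The functional \eqref{formula} is the free Fisher information of Voiculescu (1993), in the rectangular form of Benaych-Georges (2009). It appears in the error of matrix denoising under independent Gaussian noise (Maillard et al., 2022; Pourkamali and Macris, 2024). Jekel (2020) proves that classical Fisher information converges to free Fisher information for uniformly log-concave matrix models; our mixtures need not be log-concave. Transforming sample eigenvalues goes back to Stein (1975); see also Ledoit and P\'ech\'e (2011) and, for polynomial transformations, Semerjian (2024). We fit the transformation by score matching (Cox, 1985; Hyv\"arinen, 2005), as Newey (1988) does for scalar errors. Inference based on the randomness of the regressors is in the spirit of Barrios et al.\ (2012). To our knowledge, the efficiency bound, its attainment, and the convergence of Fisher information for general $\Omega$ are new.

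Section 2 presents the estimator and the main theorems. Section 3 compares the bound with OLS and GLS and treats stationary errors. Section 4 concludes, and the Appendix contains the proofs.

We write $\|\cdot\|$ for the operator or Euclidean norm, $\|\cdot\|_F$ for the Frobenius norm, and $\ip AB=\tr(A'B)$. The letter $C$ denotes constants that depend only on those in the assumptions. Units and periods enter symmetrically, so unless stated otherwise we take $N\le T$, transposing the data if necessary. Limits are taken as $N\to\infty$, and all distributions may change with $(N,T)$.

\section{Spectral Generalized Least Squares}

The model is $y_{it}=x_{it}'\beta+u_{it}$, with $\beta\in\mathbb R^d$ and $d$ fixed. In terms of $N\times T$ matrices,
\[
Y=\sum_{a=1}^d\beta_aX_a+U,\qquad \Omega=\operatorname{var}(\vc U).
\]
Fix $\kappa\ge1$, and let $\mathcal S_\kappa$ be the set of all $NT\times NT$ covariance matrices with eigenvalues in $[1/\kappa,\kappa]$.

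\subsection{Population information}

For a pair $O=(O_1,O_2)$ of orthogonal matrices, let $\Omega_O$ be the covariance matrix of $\vc(O_1UO_2')$. We call the set of all $\Omega_O$ the \emph{orbit} of $\Omega$. For example, the orbit of $I_T\otimes\Sigma$ consists of the matrices $I_T\otimes\Sigma^*$ in which $\Sigma^*$ has the eigenvalues of $\Sigma$. The class $\mathcal S_\kappa$ is a union of orbits, so being minimax on every orbit is much stronger than being minimax on $\mathcal S_\kappa$.

Let $\vc U^G\sim\cN(0,\Omega)$, and let $\bar U=O_1U^GO_2'$ with $O_1,O_2$ independent and Haar distributed. Let $\bar p$ be the density of $\bar U$, and define
\[
\xi(u)=-\nabla\log\bar p(u),\qquad \Phi_{NT}(\Omega)=\frac1{NT}E\|\xi(\bar U)\|_F^2 .
\]
The number $\Phi_{NT}(\Omega)$ is constant on orbits. Infeasible GLS makes the regressors orthogonal to $\Omega^{-1}\vc U$. We shall make them orthogonal to an approximation of $\xi(U)$ of the form
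\[
g_\theta(U)=\sum_{k=0}^K\theta_kg_k(U),\qquad g_k(U)=R^kU,\qquad R=(I_N+UU'/T)^{-1}.
\]
The term $k=0$ alone gives OLS. Since $R^kU=U(I_T+U'U/T)^{-k}$, these transformations respond to serial as well as cross-sectional correlation.

Let $\Psi_N$ and $\Psi_T$ be the cross-sectional and serial covariance matrices of the regressors, defined in Assumption \ref{aX} below. Put
\begin{equation}\label{VD}
\begin{aligned}
r_j&=\frac{\tr(\Psi_NR^j)}N, & q_j&=\frac{\tr(\Psi_TU'R^jU)}{T^2},\\
D_k&=r_k-\sum_{j=1}^kr_jq_{k+1-j},\qquad & V_{kl}&=\frac{\tr\{g_k(U)'\Psi_Ng_l(U)\Psi_T\}}{NT},
\end{aligned}
\end{equation}
for $0\le k,l\le K$. We shall see that the estimating equation based on $g_\theta$ has slope proportional to $\theta'D$ and variance proportional to $\theta'V\theta$.

\subsection{Implementation}

\subsubsection{The estimator and its standard error}

Let $\widetilde\beta$ be the OLS estimator, $\wh U$ its residual matrix, and $\wh Q=(\ip{X_a}{X_b}/NT)_{a,b\le d}$. Set
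\[
\wh\Psi_N=\frac{\sum_aX_aX_a'}{T\tr\wh Q},\qquad \wh\Psi_T=\frac{\sum_aX_a'X_a}{N\tr\wh Q}.
\]
Compute $\wh D$ and $\wh V$ from \eqref{VD} with $(\wh U,\wh\Psi_N,\wh\Psi_T)$ in place of $(U,\Psi_N,\Psi_T)$, and let
\[
\wh\theta=(\wh V+I/K)^{-1}\wh D,\qquad \wh\Phi=\wh\theta'\wh D .
\]
The \emph{spectral GLS} estimator is
\begin{equation}\label{est}
\wh\beta=\widetilde\beta+(NT\wh\Phi\wh Q)^{-1}\big(\ip{X_a}{g_{\wh\theta}(\wh U)}\big)_{a\le d},
\end{equation}
and its variance is estimated by $(NT\wh\Phi\wh Q)^{-1}$.

\subsubsection{Choice of the tuning parameter}

We assume throughout that $K\to\infty$ and $\log K/\log N\to0$. One choice is $K=\lceil\log N\rceil$. The computation needs one $N\times N$ eigendecomposition, and no $NT\times NT$ matrix is formed.

\subsection{The effect of estimating the weights}

Existing theories of feasible GLS show that estimating the weights has a negligible effect. Here it has a first-order effect.

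\textbf{A simple example.} Let $d=1$ and let the $x_{it}$ be independent with unit variance. Let $\wh\beta_R$ be ordinary feasible GLS with the ridge weight $I_T\otimes(I_N+\wh U\wh U'/T)^{-1}$. Here $D_1=r_1(1-q_1)$, and Lemma \ref{Lexp} gives
\[
\sqrt{NT}(\wh\beta_R-\beta)=\frac{\ip X{RU}}{r_1\sqrt{NT}}+q_1\sqrt{NT}(\widetilde\beta-\beta)+o_P(1),\qquad q_1=\frac NT(1-r_1).
\]
Unless $N/T\to0$, a fraction of the OLS error survives, and the usual standard error ignores it. The sum in the definition of $D_k$ measures this feedback, and \eqref{est} removes it.

\subsection{Asymptotic results}

\begin{assum}\label{aX}
(i) $X_a=AZ_aB'$, where $A$ $(N\times N_1)$ and $B$ $(T\times T_1)$ are unknown and nonrandom, $N_1\le CN$, $T_1\le CT$, and $\|A\|+\|B\|\le C$. The matrices $\Psi_N=AA'$ and $\Psi_T=BB'$ are normalized to have traces $N$ and $T$.\\
(ii) The vectors $z_{jr}=(Z_{1,jr},\dots,Z_{d,jr})'$ are independent of each other and of $U$. They have mean zero and variance $Q$, with $\|Q^{-1}\|\le C$ and $E\|z_{jr}\|^8\le C$.
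\end{assum}

\begin{assum}\label{aU}
$\|U\|_F^2=O_P(NT)$ and $\sum_{j,r}(A'UB)_{jr}^4=O_P(NT)$.
\end{assum}

\begin{assum}\label{aL}
$\vc U=Le$ and $\Omega=LL'\in\mathcal S_\kappa$, where $e$ is a finite or infinite sequence of independent variables with mean zero, variance one and $Ee_m^4\le C$.
\end{assum}

Assumption \ref{aX} allows unknown correlation of the regressors in both directions, provided it is separable. Assumption \ref{aU} is all that inference requires of the errors. If the columns of $A$ and $B$ have bounded $\ell_1$-norms, it holds whenever $Eu_{it}^4\le C$, whatever the dependence. Assumption \ref{aL} is used for efficiency. It implies Assumption \ref{aU}, because each $(A'UB)_{jr}$ is then a linear form in $e$ whose coefficients have bounded norm.

Our first theorem evaluates the information. Let $\mu_{NT}$ put mass $1/(2N)$ at each of $\pm s_1,\dots,\pm s_N$, where the $s_i$ are the singular values of $U^G/\sqrt T$.

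\begin{thm}\label{T1}
Let $\Omega\in\mathcal S_\kappa$.\\
(i) Suppose that $N/T\to c\in[0,1]$ and $E\mu_{NT}\to\mu$ weakly. Then $\Phi_{NT}(\Omega)$ converges to \eqref{formula}, in which a term with a zero coefficient is omitted. In particular, $\mu$ has a density $\rho\in L^3$ if $c>0$, and $\int x^{-2}d\mu<\infty$ if $c<1$.\\
(ii) With no convergence assumption,
\[
\min_{\theta\in\mathbb R^{K+1}}\Big\{\frac1{NT}E\|\xi(\bar U)-g_\theta(\bar U)\|_F^2+\frac{\|\theta\|^2}K\Big\}\to0 .
\]
\end{thm}

Every sequence has a subsequence to which part (i) applies. Next comes the lower bound. A loss $\ell\ge0$ is \emph{bowl-shaped} if its sublevel sets are closed, convex and symmetric. Let $E_{\beta,\Omega}$ denote expectation when $\vc U\sim\cN(0,\Omega)$.

\begin{thm}\label{T2}
Suppose that Assumption \ref{aX} holds, $\Omega\in\mathcal S_\kappa$, and $\Phi_{NT}(\Omega)Q\to\Gamma$. Let $\wh b$ be any sequence of estimators, possibly depending on $\Omega$ and on the law of the regressors. For every $\beta_0$ and every bowl-shaped $\ell$,
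\[
\lim_{H\to\infty}\liminf_{N\to\infty}\sup_{\|\beta-\beta_0\|\le H/\sqrt{NT}}\int E_{\beta,\Omega_O}\,\ell\big(\sqrt{NT}(\wh b-\beta)\big)\,dO\ \ge\ E\ell\big(\cN(0,\Gamma^{-1})\big),
\]
where $dO$ is Haar measure. The same bound therefore holds for the maximum risk over the orbit.
\end{thm}

\begin{thm}\label{T3}
Suppose that Assumption \ref{aX} holds, $\Omega\in\mathcal S_\kappa$, and one of the following holds:\\
(a) $\Psi_N=I$, $\Psi_T=I$, and Assumption \ref{aL} is satisfied;\\
(b) $U$ is distributed as $\bar U$;\\
(c) $\Psi_N=I$ and $U$ is Gaussian with $\Omega=I_T\otimes\Sigma$, or the same with the axes exchanged.\\
Then $\wh\Phi-\Phi_{NT}(\Omega)=o_P(1)$, $\wh Q-Q=o_P(1)$, and
\[
\{NT\,\Phi_{NT}(\Omega)\,Q\}^{1/2}(\wh\beta-\beta)\overset d\to\cN(0,I_d).
\]
\end{thm}

Case (a) holds along every sequence in $\mathcal S_\kappa$, and $\wh\beta-\beta$ does not depend on $\beta$. So for bounded continuous $\ell$, the maximum risk of $\wh\beta$ over an orbit converges to the bound of Theorem \ref{T2}. One estimator is thus asymptotically minimax on all orbits at once, and non-normality does not change its limit. Case (b) shows that Theorem \ref{T2} is sharp for every design in Assumption \ref{aX}.

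Inference needs none of (a)--(c). Given $U$, the asymptotic variance of $\sqrt{NT}(\widetilde\beta-\beta)$ is $V_{00}Q^{-1}$.

\begin{thm}\label{T4}
Under Assumptions \ref{aX} and \ref{aU}, for every $\alpha\in(0,1)$,
\[
\liminf\Pr\big\{NT\wh\Phi\,(\wh\beta-\beta)'\wh Q(\wh\beta-\beta)\le\chi^2_{d,1-\alpha}\big\}\ge1-\alpha,
\]
and the same is true of the $t$-interval for any fixed linear combination of $\beta$. Moreover, $1/\wh\Phi\le V_{00}+o_P(1)$.
\end{thm}

\begin{remark}[Fixed effects]
Suppose that $y_{it}$ and $x_{it}$ contain arbitrary additive unit and time effects. Multiply the data on each side by a matrix of orthonormal contrasts. This removes the effects and leaves an $(N-1)\times(T-1)$ panel. Assumptions \ref{aX} and \ref{aL} are preserved, as are the conditions $\Psi_N=I$ and $\Psi_T=I$. The theorems then apply to the transformed panel.
\end{remark}

\section{Comparison with OLS and infeasible GLS}

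\subsection{The gain and the loss}

When $\Psi_N=I$ and $\Psi_T=I$, OLS and infeasible GLS have asymptotic variances $(\Phi_{OLS}Q)^{-1}$ and $(\Phi_{GLS}Q)^{-1}$, where
\[
\Phi_{OLS}=NT/\tr\Omega,\qquad \Phi_{GLS}=\tr(\Omega^{-1})/NT .
\]
Let $v_N$ and $v_T$ be the variances of the eigenvalues of $\Sigma_N=EUU'/T$ and $\Sigma_T=EU'U/N$.

\begin{pro}\label{P1}
Let $\Omega\in\mathcal S_\kappa$. There is $c_0>0$, depending only on $\kappa$, such that:\\
(i) $\Phi_{OLS}\le\Phi_{NT}(\Omega)\le\Phi_{GLS}$.\\
(ii) $\Phi_{NT}(\Omega)-\Phi_{OLS}\ge c_0(v_N+v_TN/T)^2-o(1)$.\\
(iii) If $N/T\to0$, then $\Phi_{NT}(\Omega)-\tr(\Sigma_N^{-1})/N\to0$.\\
(iv) If $\Omega=I_T\otimes\Sigma$, then for all $N$ and $T$, including $N>T$,
\[
\Phi_{GLS}-\Phi_{NT}(\Omega)\ge c_0\,\frac N{N+T}\Big(\frac{\Phi_{GLS}}{\Phi_{OLS}}-1\Big).
\]
\end{pro}

Take $\Omega=I_T\otimes\Sigma$ with $v_N$ bounded away from zero, and apply (ii) and (iii) to the transpose when $N>T$. If $N/T\to0$, the whole gain from GLS is available. If $N/T\to\infty$, none of it is, and OLS is minimax. If $N/T$ has a positive finite limit, even a limit above one, spectral GLS strictly improves on OLS, and no estimator matches GLS over the orbit.

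\subsection{Stationary errors}

Stationarity distinguishes a basis for the time axis. It can be exploited by rearranging or filtering the data before computing \eqref{est}. In this subsection $N$ always counts units and $T$ periods, and both diverge.

\begin{cor}\label{C1}
Let Assumptions \ref{aX} and \ref{aL} hold with $A=I_N$ and $B=I_T$. Suppose that $Eu_tu_{t-h}'=\Omega_h$ and $\lim_{m\to\infty}\limsup\sum_{m<|h|<T}\|\Omega_h\|^2=0$. Let $N/T\to0$, and choose $b\to\infty$ with $Nb^2/T\to0$. Stack each $b$ consecutive periods into one column, and compute \eqref{est} from the resulting $Nb\times\lfloor T/b\rfloor$ panel. Then
\[
(NT\Phi_{GLS}Q)^{1/2}(\wh\beta-\beta)\overset d\to\cN(0,I_d).
\]
If $N/T\not\to0$, no estimator attains the risk of infeasible GLS uniformly over these models (for $\kappa>1$).
\end{cor}

So without sparsity, $N=o(T)$ is the exact condition for matching GLS, and it is needed even for Gaussian errors. The next result covers every ratio $N/T$ in the Parks model with a common autoregression. Only the unit axis is rotated.

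\begin{cor}\label{C2}
Let Assumption \ref{aX} hold with $\Psi_N=I$. Let $u_t=\sum_{j=1}^p\lambda_ju_{t-j}+\varepsilon_t$ be stationary, where $\lambda$ is fixed, unknown and stable, the $\varepsilon_t$ are independent $\cN(0,\Sigma)$, and $I_T\otimes\Sigma\in\mathcal S_\kappa$. Let $\Pi(\lambda)$ be the $(T-p)\times T$ quasi-differencing matrix, and suppose that
\[
T^{-1}\tr\{\Pi(\lambda)\Psi_T\Pi(\lambda)'\}\;\Phi_{NT}(I_T\otimes\Sigma)\,Q\to\Gamma .
\]
Let $\wh\lambda$ be the pooled least squares estimator from the OLS residuals, rounded to the grid $(NT)^{-1/2}\mathbb Z^p$. Compute \eqref{est} from $Y\Pi(\wh\lambda)'$ and $X_a\Pi(\wh\lambda)'$. Then $\sqrt{NT}(\wh\beta-\beta)\overset d\to\cN(0,\Gamma^{-1})$. The bound of Theorem \ref{T2} holds with this $\Gamma$ over the matrices $O_1\Sigma O_1'$, even if $\lambda$ is known.
\end{cor}

\section{Conclusions}

Improving on OLS does not require a consistent estimate of the error covariance matrix. The attainable precision is determined by the singular values of the errors, and a one-step estimator reaches it with a valid standard error.

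The results have limits. We ask far less of the error covariance than Bai, Choi and Liao (2019), but more of the regressors, and persistent policy dummies are not covered. For general correlated regressors, optimality is proved only on average over an orbit. For stationary errors with a nonseparable covariance and $N$ comparable to $T$, an estimator that uses stationarity may do better than \eqref{est}; we do not determine the bound for that smaller model. Finite-sample performance has not been studied here.

\appendix
\section{Appendix}

Call a random quantity \emph{negligible} if it is $O_P(K^CN^{-1/4})$ for some $C$. It remains negligible, and hence $o_P(1)$, when multiplied by $O_P(K^C)$. Maxima over $k,l\le K$ are handled by summing conditional second moments. Write $M=U/\sqrt T$ and $G_k=R^kM$, so that $\|G_k\|_F\le\|M\|_F$. A superscript $0$ on a quantity in \eqref{VD} means that $\Psi_N$ and $\Psi_T$ are replaced by identities.

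Since $r_j,q_j\in[0,1]$ for $j\ge1$, we have $|D_k|\le K+1$. Also $D_0=1$, and $V$ is positive semidefinite. The same holds for $\wh D$ and $\wh V$. We use five standard facts.

\begin{itemize}
\item[(F1)] If the vectors $v_j$ are independent and centered with bounded fourth moments, then $\sum_{j,k}w_{jk}v_{j,a}v_{k,b}$ has variance at most $C\sum w_{jk}^2$.
\item[(F2)] If $W$ is a centered Gaussian $N\times T$ matrix with $\|\operatorname{var}(\vc W)\|\le\kappa$, a net argument gives $\Pr(\|W\|>C\sqrt{N+T}+t)\le e^{-t^2/C}$.
\item[(F3)] If $u\sim\cN(0,\Omega)$ and $g$ is Lipschitz, then $u'\Omega^{-1}g(u)-\dv g(u)$ has mean zero and variance $Eg'\Omega^{-1}g+E\tr\{(\nabla g)^2\}$ (see Bellec and Zhang, 2021).
\item[(F4)] Let $O$ be Haar of order $n$, and let $\Psi$ be symmetric with $\tr\Psi=n$ and $\|\Psi\|\le C$. Then $\tr(\Psi OWO')$ has mean $\tr W$ and variance at most $C\|W\|_F^2/n$. This is Schur orthogonality on traceless symmetric matrices.
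\item[(F5)] Suppose that for each $h$ the log likelihood ratio of $\beta_0+h/\sqrt{NT}$ to $\beta_0$ is $h'S-h'\Gamma h/2+o_P(1)$ under $\beta_0$, with $S\overset d\to\cN(0,\Gamma)$ and $\Gamma$ nonsingular. Then the local asymptotic minimax risk for a bowl-shaped $\ell$ is at least $E\ell(\cN(0,\Gamma^{-1}))$ (van der Vaart and Wellner, 1996, Theorem 3.11.5).
\end{itemize}

\subsection{Proofs of Theorems \ref{T1}--\ref{T4}}

\begin{lem}\label{Lder}
Let $\widetilde R=(I+M'M)^{-1}$ and $k\ge1$. For $m=1,2,3$, the $m$th derivative with respect to $M$, in a direction $\Delta$, of each of $R^k$, $\widetilde R^k$ and $R^kM$ has Frobenius norm at most $Ck^m\|\Delta\|_F^m$. For $m=2,3$ the same bound holds for the derivative of $\tr R^k$.
\end{lem}

\begin{proof}
Let $\mathcal H(M)=\left(\begin{smallmatrix}0&M\\M'&0\end{smallmatrix}\right)$. The resolvent $(\mathcal H(M)-\mathrm iI)^{-1}$ is a contraction and has $\mathrm iR$, $RM$ and $\mathrm i\widetilde R$ among its blocks. Up to a power of $\mathrm i$, each matrix in the lemma is a product of $k$ such blocks. Its $m$th derivative is a sum of $k(k+1)\cdots(k+m-1)$ terms, each a product of contractions and $m$ copies of $\mathcal H(\Delta)$. One copy suffices to bound a Frobenius norm, and two to bound a trace.
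\end{proof}

\begin{lem}\label{Lplug}
Under Assumptions \ref{aX} and \ref{aU}, $\widetilde\beta-\beta=O_P((NT)^{-1/2})$, and $\wh Q-Q$, $\wh V-V$ and $\wh D-D$ are negligible.
\end{lem}

\begin{proof}
By (F1), $\wh Q-Q=O_P((NT)^{-1/2})$. Also $E[\ip{X_a}U^2|U]\le C\|U\|_F^2$, which gives the rate of $\widetilde\beta$.

\emph{Step 1: replacing $\Psi$ by $\wh\Psi$.} Condition on $U$, and note that $\|M\|_F^2=O_P(N)$. Put $\Delta_a=X_aX_a'/T-Q_{aa}\Psi_N$ and $\widetilde\Delta_b=X_b'X_b/N-Q_{bb}\Psi_T$. For a fixed matrix $W$, (F1) gives
\[
E\{\tr(\Delta_aW)\}^2\le C\|W\|_F^2/T,\qquad E\{\tr(\widetilde\Delta_bW)\}^2\le C\|W\|_F^2/N .
\]
Since $\|R^j\|_F$ and $\|M'R^jM\|_F$ are at most $\sqrt N$ for $j\ge1$, the changes in $r_j$ and $q_j$ are negligible. The terms in the change of $V_{kl}$ that are linear in $\Delta_a$ or $\widetilde\Delta_b$ have the form above with $\|W\|_F\le C\|M\|_F^2/N$, so they are negligible too.

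It remains to bound $f=\tr(G_k'\Delta_aG_l\widetilde\Delta_b)/N$. With $F_k=A'G_kB$, $P=B'B$ and $\widetilde P=A'A$,
\begin{align*}
N^2Tf=\sum\ &F_k(i_1,t_4)P(t_1,t_2)F_l(i_2,t_3)\widetilde P(i_3,i_4)\\
&\times[Z_a(i_1,t_1)Z_a(i_2,t_2)]\,[Z_b(i_3,t_3)Z_b(i_4,t_4)],
\end{align*}
where square brackets denote subtraction of the mean. Square this sum, and partition the eight positions according to which cells $(i,t)$ coincide. The expectation of the product of brackets is bounded. It vanishes if some class is a single position or is exactly one bracketed pair.

For every other partition, the row index of each class occurs in at least two of the eight matrix factors, and so does its column index. Indeed, two positions have their row indices, or their column indices, in the same factor only if they form a bracketed pair. Summing absolute values over one index at a time with the Cauchy--Schwarz inequality then gives at most the product of the eight Frobenius norms. Hence
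\[
E[f^2|U]\le C\|P\|_F^2\|\widetilde P\|_F^2\|M\|_F^4/(N^2T)^2=O_P(1/NT).
\]

\emph{Step 2: replacing $U$ by $\wh U$.} We have $\|\wh U-U\|_F=O_P(1)$. By Lemma \ref{Lder}, the matrices $G_k$, $R^j$ and $M'R^jM=\widetilde R^{j-1}-\widetilde R^j$ change by $O_P(K/\sqrt T)$ in Frobenius norm. Since $E\|Z_aZ_a'\|_F^2\le CNT^2$, we have $\|\wh\Psi_N\|_F=O_P(\sqrt N)$ and $\|\wh\Psi_T\|_F=O_P(T/\sqrt N)$. So $r_j$ and $q_j$ change by $O_P(K/\sqrt{NT})$.

Finally, $\wh V$ is a Gram matrix for the seminorm $\{\tr(G'\wh\Psi_NG\wh\Psi_T)/N\}^{1/2}$. This seminorm is at most $O_P(\sqrt{T/N})\|G\|_F$, so each $G_k$ moves by $O_P(K/\sqrt N)$ in it. The change in the Gram matrix is therefore negligible.
\end{proof}

Define
\[
S_k=\frac{(\ip{X_a}{g_k(U)})_{a\le d}}{\sqrt{NT}},\quad S(\theta)=\sum_k\theta_kS_k,\quad \theta_U=(V+I/K)^{-1}D,\quad \Phi_U=\theta_U'D .
\]
Since $\Phi_U$ is the maximum of $2\theta'D-\theta'(V+I/K)\theta$, using only the coordinate $\theta_0$ gives
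\begin{equation}\label{ols}
1/\Phi_U\le V_{00}+1/K,\qquad\text{and likewise}\qquad 1/\wh\Phi\le\wh V_{00}+1/K .
\end{equation}

\begin{lem}\label{Lexp}
Let Assumptions \ref{aX} and \ref{aU} hold.\\
(i) For each fixed $H$, uniformly in $k\le K$ and $\|h\|\le H$, with $X_h=\sum_bh_bX_b/\sqrt{NT}$,
\[
(NT)^{-1/2}\big(\ip{X_a}{g_k(U-X_h)}\big)_{a\le d}=S_k-D_kQh+\text{negligible}.
\]
(ii) If $\theta$ is a function of $U$ with $\|\theta\|=O_P(K^C)$, then uniformly over bounded $v$,
\[
E[e^{\mathrm iv'S(\theta)}|U]=\exp(-\theta'V\theta\,v'Qv/2)+o_P(1).
\]
(iii) Both $\wh\Phi-\Phi_U$ and $\sqrt{NT}(\wh\beta-\beta)-(\Phi_UQ)^{-1}S(\theta_U)$ are negligible.
\end{lem}

\begin{proof}
(i) The derivative of $g_k$ at $U$ is
\[
\nabla g_k[\Delta]=R^k\Delta-\sum_{j=1}^kR^j\Delta M'R^{k+1-j}M-\sum_{j=1}^kG_j\Delta'G_{k+1-j}.
\]
Therefore
\begin{equation}\label{jac}
\frac{E[\ip{X_a}{\nabla g_k[X_b]}|U]}{NT}=Q_{ab}\Big(D_k-\frac1T\sum_{j=1}^kV_{j,k+1-j}\Big)=Q_{ab}D_k+O(k/T),
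\end{equation}
because $\|G_j\|\le1$ for $j\ge1$. By Lemma \ref{Lder} and (F1), the conditional variance of $\ip{X_a}{\nabla g_k[X_b]}/NT$ is at most $CK^2/NT$. By Lemma \ref{Lder} again, the Taylor remainder of $g_k(U-X_h)$ has Frobenius norm at most $CK^2\|X_h\|_F^2/\sqrt T$. Since $\|X_h\|_F=O_P(1)$ and $\|X_a\|_F=O_P(\sqrt{NT})$, part (i) follows.

(ii) We have $S(\theta)=\sum_{j,r}w_{jr}z_{jr}$ with $w=A'g_\theta(U)B/\sqrt{NT}$ and $\sum w_{jr}^2=\theta'V\theta=O_P(K^C)$. For $k\ge1$, the entries of $A'g_kB$ are at most $C\sqrt T$ and their squares sum to at most $CNT$. With Assumption \ref{aU} for $k=0$, this gives $\sum w_{jr}^4=O_P(K^C/N)$. Hence $\sum|w_{jr}|^3$ is negligible. Replacing the $z_{jr}$ one at a time by Gaussian vectors changes the characteristic function by at most $C\|v\|^3\sum|w_{jr}|^3$.

(iii) The inverses that define $\wh\theta$ and $\theta_U$ have norm at most $K$. So $\wh\theta-\theta_U$, $\wh\Phi-\Phi_U$ and $\wh\theta'D-\wh\Phi$ are negligible by Lemma \ref{Lplug}. Apply (i) at $h=\sqrt{NT}(\widetilde\beta-\beta)=O_P(1)$:
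\[
\sqrt{NT}(\wh\beta-\beta)=h+(\wh\Phi\wh Q)^{-1}\{S(\wh\theta)-\wh\theta'D\,Qh+\text{negligible}\}.
\]
By \eqref{ols}, $1/\wh\Phi$ and $1/\Phi_U$ are $O_P(1)$, so the terms in $h$ cancel up to a negligible error. Since $\max_k\|S_k\|=O_P(K)$, the claim follows.
\end{proof}

We turn to the score of the mixture. Put $\varphi_k(x)=x/(1+x^2)^k$ and
\[
\bar D_k=\frac{E\ip{\xi(\bar U)}{g_k(\bar U)}}{NT},\qquad \bar V_{kl}=\frac{E\ip{g_k(\bar U)}{g_l(\bar U)}}{NT},\qquad \bar\theta=(\bar V+I/K)^{-1}\bar D .
\]

\begin{lem}\label{Lscore}
Let $\Omega\in\mathcal S_\kappa$, and let $\bar U=\sqrt T\sum_{i\le N}s_ia_ib_i'$ be a singular value decomposition. Then $\xi(\bar U)=\sqrt T\sum_i\xi_ia_ib_i'$ for some real $\xi_i$, and:\\
(i) Almost surely, $\eta_i=\kappa s_i-\xi_i$ satisfies $\eta_i\ge0$ and $(\eta_i-\eta_j)(s_i-s_j)\ge0$.\\
(ii) $\max_i(s_i+|\xi_i|)$ has bounded fourth moment, and is at most $C$ with probability tending to one.\\
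(iii) $\bar D_k=ED_k^0(\bar U)+O(k/T)$. For fixed $k$, $N^{-1}\sum_i\xi_i\varphi_k(s_i)-D_k^0(\bar U)\to0$ in $L^2$.\\
(iv) $\Phi_{NT}(\Omega)\le(1-N/T)\,E\,N^{-1}\sum_i\xi_i/s_i+\kappa N/T$.
\end{lem}

\begin{proof}
Invariance of $\bar p$ gives $\xi(O_1uO_2')=O_1\xi(u)O_2'$. A rectangular diagonal $u$ is unchanged by a joint sign change of row $i$ and column $i$, and by a sign change of a column $r>N$. So is $\xi(u)$, which is therefore diagonal. This proves the representation.

(i) Up to a constant, $\log\bar p(u)+\kappa\|u\|_F^2/2$ equals
\[
\log\int\exp\{\vc(u)'(\kappa I-\Omega_O^{-1})\vc(u)/2\}\,dO,
\]
which is convex by H\"older's inequality. Its gradient $\kappa u-\xi(u)$ is thus a monotone map. Compare a diagonal $u$ with the matrix obtained by changing the sign of $s_i$, and with the one obtained by exchanging $s_i$ and $s_j$. Since $s_i>0$ almost surely, this gives the two inequalities. (The argument is standard for invariant convex functions; see Lewis, 1995.)

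(ii) Let $\vc W=\Omega_O^{-1}\vc\bar U$. Differentiating $\bar p$ gives $\xi(\bar U)=E[W|\bar U]$. Apply (F2) to $\bar U$ and $W$ given $O$. Then apply Jensen's inequality to the convex function $(\|W\|/\sqrt T-C)_+^4$.

(iii) By (F3) given $O$, and Lemma \ref{Lder}, $\ip W{g_k(\bar U)}-\dv g_k(\bar U)$ has mean zero and variance at most $C(k+1)^2NT$. The same is true of its conditional expectation $\ip{\xi(\bar U)}{g_k(\bar U)}-\dv g_k(\bar U)$. Now $\ip\xi{g_k}=T\sum_i\xi_i\varphi_k(s_i)$, while \eqref{jac} with independent standard regressors gives $\dv g_k/NT=D_k^0+O(k/T)$.

(iv) Both $\xi$ and $\nabla\xi$ grow at most polynomially, so integration by parts gives $E\|\xi\|_F^2=E\dv\xi$. Complete the $b_i$ to an orthonormal basis. For $r>N$, rotating $b_i$ toward $b_r$ shows that $\nabla\xi[a_ib_r']=(\xi_i/s_i)a_ib_r'$. Each of the other $N^2$ directions $a_ib_j'$ contributes at most $\kappa$ to the divergence, by the convexity in (i).
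\end{proof}

\begin{lem}\label{Luniv}
In each case of Theorem \ref{T3}, Assumption \ref{aU} holds and $V-\bar V$ and $D-\bar D$ are negligible. Moreover, $r_j^0(\bar U)-Er_j^0(\bar U)\to0$ in $L^2$ for each $j$.
\end{lem}

\begin{proof}
Assumption \ref{aL} holds in cases (a) and (c), and holds given $O$ in case (b). This gives Assumption \ref{aU}.

On each axis, either $\Psi$ is the identity or the law of $U$ is invariant under rotations of that axis. If it is invariant on the left, replace $U$ by $O_1U$ with $O_1$ independent and Haar. This leaves $q_j$ unchanged. Apply (F4) with $W=R^j/N$ and $W=G_l\Psi_TG_k'/N$, both of Frobenius norm $O_P(1)$. It shows that replacing $\Psi_N$ by $I$ has a negligible effect. On the right, use $W=M'R^jM/T$ and $W=G_k'G_l/N$. Thus $V-V^0$ and $D-D^0$ are negligible.

The remaining quantities depend only on singular values, so we may assume that $\vc U=Le$. We have
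\[
q_j^0=(N/T)(r_{j-1}^0-r_j^0),\qquad V_{kl}^0=r_{k+l-1}^0-r_{k+l}^0\quad(k+l\ge1),
\]
and $V^0_{00}=\tr\Omega/NT+O_P((NT)^{-1/2})$ by (F1). Let $f=r_j^0$ and $\bar f=Ef(U^G)$. In view of Lemma \ref{Lscore}(iii), it suffices to show that $E(f(U)-\bar f)^2\le Cj^3/\sqrt T$, both for $U$ and for $U^G$.

We use Lindeberg's method, as in Chatterjee (2006). The columns $L_m$ of $L$ satisfy $\|L_m\|^2\le\kappa$ and $\sum_m\|L_m\|^2\le\kappa NT$. By Lemma \ref{Lder}, the first three derivatives of $f$ in $e_m$ are bounded by
\[
\frac{Cj\|L_m\|}{\sqrt{NT}},\qquad\frac{Cj^2\|L_m\|^2}{NT},\qquad\frac{Cj^3\|L_m\|^3}{NT^{3/2}} .
\]
Since $|f-\bar f|\le1$, the last bound also holds for the third derivative of $(f-\bar f)^2$. Replacing the $e_m$ one at a time by Gaussian variables thus changes $E(f-\bar f)^2$ by at most $Cj^3/\sqrt T$. Finally, $f$ is $Cj/\sqrt{NT}$-Lipschitz in $U$, so the Gaussian Poincar\'e inequality gives $\operatorname{var}f(U^G)\le Cj^2/NT$.
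\end{proof}

For a symmetric probability measure $\mu$ with compact support, $c\in[0,1]$, and an odd $C^1$ function $\varphi$, define
\[
\mathcal D(\varphi)=c\iint\varphi[x,y]\,d\mu(x)d\mu(y)+(1-c)\int\varphi[x,0]\,d\mu(x),
\]
where $\varphi[x,y]=(\varphi(x)-\varphi(y))/(x-y)$ and $\varphi[x,x]=\varphi'(x)$. If $\varphi(x)=xf(x^2)$, averaging over the sign of $y$ gives $\mathcal D(\varphi)=\int f(x^2)d\mu+c\iint y^2f[x^2,y^2]\,d\mu\,d\mu$. In particular,
\begin{equation}\label{Dk}
\mathcal D(\varphi_k)=\int\frac{d\mu}{(1+x^2)^k}-c\sum_{j=1}^k\int\frac{d\mu}{(1+x^2)^j}\int\frac{y^2\,d\mu}{(1+y^2)^{k+1-j}} .
\end{equation}
This equals $D_k^0(\bar U)$ when $\mu=\mu_{NT}$ and $c=N/T$. The next lemma is a rectangular version of Voiculescu's formula; we include a proof.

\begin{lem}\label{Lfree}
Suppose that an odd $\psi\in L^2(\mu)$ satisfies $\int\psi\varphi\,d\mu=\mathcal D(\varphi)$ for all odd $C^1$ functions $\varphi$. Then $\int x^{-2}d\mu<\infty$ if $c<1$, $\mu$ has a density $\rho\in L^3$ if $c>0$, and $\int\psi^2d\mu$ equals \eqref{formula}.
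\end{lem}

\begin{proof}
Norms are those of $L^2(\mu)$. Let $k_\delta(x)=x/(x^2+\delta^2)$ and $w_\delta=\int(x^2+\delta^2)^{-1}d\mu$. Direct calculation gives
\begin{equation}\label{kdelta}
\mathcal D(k_\delta)=c\delta^2w_\delta^2+(1-c)w_\delta .
\end{equation}
Since $\|k_\delta\|^2\le w_\delta$, we get $(1-c)^2w_\delta\le\|\psi\|^2$. If $c<1$, it follows that $w_0<\infty$, and letting $\delta\to0$ in \eqref{kdelta} gives $\int\psi(x)x^{-1}d\mu=(1-c)w_0$.

Put $\zeta=\psi-(1-c)/x$, with $\zeta=\psi$ if $c=1$. Then
\[
\|\psi\|^2=\|\zeta\|^2+(1-c)^2w_0,\qquad \int\zeta\varphi\,d\mu=c\iint\varphi[x,y]\,d\mu\,d\mu .
\]
The second identity holds for all $C^1$ functions, because both sides vanish for even ones. If $c=0$, then $\zeta=0$ and we are done.

Let $c>0$ and $\mathcal G(z)=\int(z-x)^{-1}d\mu$. Taking $\varphi=(z-x)^{-1}$ gives $\int\zeta(x)(z-x)^{-1}d\mu=c\,\mathcal G(z)^2$. Let $\mathsf x\sim\mu$, and let $\mathsf c$ be an independent standard Cauchy variable. Then $\mathsf x+\epsilon\mathsf c$ has density $\rho_\epsilon(t)=-\operatorname{Im}\mathcal G(t+\mathrm i\epsilon)/\pi$. Taking imaginary parts in the last identity,
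\[
E[\zeta(\mathsf x)\,|\,\mathsf x+\epsilon\mathsf c=t]=2c\operatorname{Re}\mathcal G(t+\mathrm i\epsilon).
\]
The second moment of this conditional expectation tends to $\|\zeta\|^2$ as $\epsilon\to0$, as one sees by approximating $\zeta$ with bounded continuous functions.

By Cauchy's theorem $\int\mathcal G(t+\mathrm i\epsilon)^3dt=0$, whose imaginary part reads $3\int(\operatorname{Re}\mathcal G)^2\rho_\epsilon=\pi^2\int\rho_\epsilon^3$. Hence $(4\pi^2c^2/3)\int\rho_\epsilon^3\to\|\zeta\|^2$. The $\rho_\epsilon$ are thus bounded in $L^3$, so $\mu$ has a density $\rho\in L^3$, and $\rho_\epsilon\to\rho$ in $L^3$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{T1}.} (i) It suffices to prove convergence along a further subsequence of any subsequence. Let $\gamma_{NT}$ put mass $1/(2N)$ at each point $\pm(s_i,\xi_i)$. Realize all the variables on one probability space. By Lemmas \ref{Lscore} and \ref{Luniv} and \eqref{Dk}, there is a subsequence along which, almost surely, the $\gamma_{NT}$ are eventually supported in a fixed square, and for all $j$ and $k$,
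\[
\int(1+x^2)^{-j}d\gamma_{NT}\to\int(1+x^2)^{-j}d\mu,\qquad \int y\varphi_k(x)\,d\gamma_{NT}\to\mathcal D(\varphi_k).
\]
Fix such an outcome and any weak limit point $\gamma$. The first limits identify the symmetric first marginal of $\gamma$ as $\mu$, which therefore has compact support. By the second, the bounded odd function $\psi(x)=E_\gamma[y|x]$ satisfies $\int\psi\varphi_k\,d\mu=\mathcal D(\varphi_k)$.

The span of the $\varphi_k$ is $x$ times the polynomials in $(1+x^2)^{-1}$. By Weierstrass' theorem it is $C^1$-dense among odd functions on a compact interval. So $\psi$ satisfies the hypothesis of Lemma \ref{Lfree}, and is determined by $\mu$ and $c$. Write $\Phi=\int\psi^2d\mu$, which equals \eqref{formula}.

\emph{Case $c>0$.} By Lemma \ref{Lscore}(i), any two points of the support of $\gamma_{NT}$ satisfy
\[
(x-x^*)\{(\kappa x-y)-(\kappa x^*-y^*)\}\ge0 .
\]
This property passes to the support of $\gamma$. The ranges of $\kappa x-y$ above distinct values of $x$ then span intervals with disjoint interiors. So only countably many $x$ have more than one $y$ above them. By Lemma \ref{Lfree}, $\mu$ has no atoms, and hence $y=\psi(x)$ $\gamma$-almost everywhere. Thus $\int y^2d\gamma=\Phi$ for every limit point, and $N^{-1}\sum\xi_i^2\to\Phi$ almost surely. Lemma \ref{Lscore}(ii) gives uniform integrability, so $\Phi_{NT}(\Omega)=E\,N^{-1}\sum\xi_i^2\to\Phi$.

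\emph{Case $c=0$.} Here $\Phi=w_0$. Jensen's inequality and Fatou's lemma give $\liminf\Phi_{NT}(\Omega)\ge\Phi$. For the reverse inequality, $\xi_i\le\kappa s_i$ implies
\[
\xi_i/s_i\le\xi_ik_\delta(s_i)+\kappa\delta^2/(s_i^2+\delta^2).
\]
Lemma \ref{Lscore}(iv), uniform integrability and \eqref{kdelta} then give $\limsup\Phi_{NT}(\Omega)\le w_\delta+\kappa\delta^2w_\delta$. Let $\delta\to0$.

(ii) The objective equals $\Phi_{NT}(\Omega)-2\theta'\bar D+\theta'(\bar V+I/K)\theta$. Pass to a subsequence as in (i). Then $\bar D_k\to\int\psi\varphi_k\,d\mu$ and $\bar V_{kl}\to\int\varphi_k\varphi_l\,d\mu$. At a fixed $\theta$ with finitely many nonzero coordinates, the objective therefore tends to $\int(\psi-\sum\theta_k\varphi_k)^2d\mu$. This can be made arbitrarily small. \hfill$\Box$

\medskip
The minimum in part (ii) is attained at $\bar\theta$ and equals $\Phi_{NT}(\Omega)-\bar\theta'\bar D$. Also $\bar\theta'\bar V\bar\theta=\bar\theta'\bar D-\|\bar\theta\|^2/K$. Consequently
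\begin{equation}\label{bar}
\bar\theta'\bar D=\Phi_{NT}(\Omega)+o(1),\qquad \bar\theta'\bar V\bar\theta=\Phi_{NT}(\Omega)+o(1).
\end{equation}
Further, $E\ip{\xi(\bar U)}{\bar U}=NT$ and $\xi(\bar U)=E[W|\bar U]$. The Cauchy--Schwarz and Jensen inequalities give
\begin{equation}\label{between}
1/\kappa\le NT/\tr\Omega\le\Phi_{NT}(\Omega)\le\tr(\Omega^{-1})/NT\le\kappa .
\end{equation}

\noindent\textbf{Proof of Theorem \ref{T2}.} The Haar average of the risks is the risk in the model whose error is $\bar U$. In that model, under $\beta_0$, the log likelihood ratio is
\[
\Lambda(h)=\log\frac{\bar p(\bar U-X_h)}{\bar p(\bar U)}=\int_0^1\ip{X_h}{\xi(\bar U-tX_h)}\,dt .
\]
Put $F=\xi-g_{\bar\theta}$ and $\epsilon^2=E\|F(\bar U)\|_F^2/NT$. By Theorem \ref{T1}(ii), $\epsilon\to0$. The law of $F(\bar U)$ is invariant under rotations on both sides, so $E\ip v{F(\bar U)}^2=\epsilon^2\|v\|_F^2$ for every fixed $v$.

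Joint convexity of $(a,b)\mapsto a^2/b$ and the formula for a Gaussian shift give
\[
\int\bar p(u+v)^2/\bar p(u)\,du\le\exp(\kappa\|v\|_F^2).
\]
Hence, by the Cauchy--Schwarz inequality, for $0\le t\le1$,
\[
E\big[\,|\ip{X_h}{F(\bar U-tX_h)}|\;\big|\,X\big]\le\epsilon\|X_h\|_F\exp(\kappa\|X_h\|_F^2/2)=o_P(1).
\]
We may therefore replace $\xi$ by $g_{\bar\theta}$ in $\Lambda(h)$. Lemma \ref{Lexp}(i) gives
\[
\Lambda(h)=h'S(\bar\theta)-\tfrac12\bar\theta'D\,h'Qh+o_P(1).
\]
By Lemma \ref{Luniv} and \eqref{bar}, both $\bar\theta'D\,Q$ and $\bar\theta'V\bar\theta\,Q$ converge in probability to $\Gamma$, which is nonsingular by \eqref{between}. Lemma \ref{Lexp}(ii) gives $S(\bar\theta)\overset d\to\cN(0,\Gamma)$. Now apply (F5). \hfill$\Box$

\medskip\noindent\textbf{Proof of Theorem \ref{T3}.} By Lemma \ref{Luniv}, $\theta_U-\bar\theta$ is negligible. So \eqref{bar} shows that $\Phi_U$ and $\theta_U'V\theta_U$ both equal $\Phi_{NT}(\Omega)+o_P(1)$. The theorem follows from Lemma \ref{Lplug}, Lemma \ref{Lexp}(ii)--(iii) and \eqref{between}. \hfill$\Box$

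\medskip\noindent\textbf{Proof of Theorem \ref{T4}.} The last claim follows from \eqref{ols} and Lemma \ref{Lplug}. Since $\Phi_U=O(K^C)$ and $1/\Phi_U=O_P(1)$, Lemma \ref{Lexp}(iii) gives
\[
(NT\wh\Phi\wh Q)^{1/2}(\wh\beta-\beta)=Q^{-1/2}S(\theta_U/\sqrt{\Phi_U})+o_P(1).
\]
Let $\omega^2=\theta_U'V\theta_U/\Phi_U$. It lies in $[0,1]$, because $\Phi_U=\theta_U'(V+I/K)\theta_U$. Pass to a subsequence along which $Q$ converges and $\omega$ converges in distribution to some $\omega_\infty$. By Lemma \ref{Lexp}(ii), the display converges in distribution to $\omega_\infty$ times an independent standard normal vector. Since $\omega_\infty\le1$, both coverage claims follow. \hfill$\Box$

\subsection{Proofs for Section 3}

\noindent\textbf{Proof of Proposition \ref{P1}.} Part (i) is \eqref{between}. For the other parts take $U=U^G$. In (ii) and (iii), pass to a subsequence along which $N/T$, $E\mu_{NT}$, $v_N$ and $v_T$ converge.

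(ii) Let $m_j=\int x^jd\mu$. Wick's formula gives
\[
E\tr\{(UU')^2\}=T^2\tr\Sigma_N^2+N^2\tr\Sigma_T^2+O(\|\Omega\|_F^2).
\]
So $m_4=(1+c)m_2^2+v$, where $v=\lim(v_N+cv_T)$. Since $\mathcal D(x)=1$ and $\mathcal D(x^3)=(1+c)m_2$,
\[
\int(\psi-x/m_2)^2d\mu=\Phi-1/m_2,\qquad \int(\psi-x/m_2)x^3d\mu=-v/m_2 .
\]
Hence $\Phi-1/m_2\ge v^2/(m_2^2m_6)$. Here $1/m_2=\lim\Phi_{OLS}$, and $m_2,m_6\le C$ by (F2).

(iii) By (F1), $E\|UU'/T-\Sigma_N\|_F^2/N\le CN/T\to0$. By the Hoffman--Wielandt inequality, the law of $x^2$ under $\mu$ is the limiting eigenvalue distribution of $\Sigma_N$. These eigenvalues lie in $[1/\kappa,\kappa]$, so $\tr(\Sigma_N^{-1})/N\to\int x^{-2}d\mu$. Apply Theorem \ref{T1}(i) with $c=0$.

(iv) Let $F=\Sigma^{-1}U-\xi(U)$. By equivariance and the identity $\xi(\bar U)=E[W|\bar U]$,
\[
E\|F\|_F^2=NT\{\Phi_{GLS}-\Phi_{NT}(\Omega)\}.
\]
By Lemma \ref{Lscore}, $\xi(U)U'$ is symmetric. Therefore $J=\Sigma^{-1}UU'-UU'\Sigma^{-1}$ equals $FU'-UF'$, and (F2) gives
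\[
(E\|J\|_F)^2\le4E\|U\|^2E\|F\|_F^2\le C(N+T)E\|F\|_F^2 .
\]
The entries of $J$ are quadratic in Gaussian variables, so hypercontractivity gives $E\|J\|_F^4\le81(E\|J\|_F^2)^2$. H\"older's inequality then gives $E\|J\|_F^2\le81(E\|J\|_F)^2$. In an eigenbasis of $\Sigma$, with eigenvalues $\sigma_i$,
\[
E\|J\|_F^2=T\sum_{i,j}\frac{(\sigma_i-\sigma_j)^2}{\sigma_i\sigma_j}=2TN^2\Big(\frac{\Phi_{GLS}}{\Phi_{OLS}}-1\Big).
\]
Combining these relations proves (iv). \hfill$\Box$

\medskip\noindent\textbf{Proof of Corollary \ref{C1}.} The stacked panel satisfies Theorem \ref{T3}(a), and the ratio of its dimensions tends to zero. By Proposition \ref{P1}(iii), its information is $\tr(\Omega_{[b]}^{-1})/(Nb)+o(1)$, where $\Omega_{[b]}$ is the covariance matrix of $b$ consecutive periods.

Let $\Omega^*\in\mathcal S_\kappa$ be the block diagonal part of $\Omega$ for these groups of periods, including a last incomplete group. Then
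\[
\|\Omega-\Omega^*\|_F^2\le NT\sum_{|h|<T}\min(1,|h|/b)\|\Omega_h\|^2=o(NT).
\]
So $|\tr\Omega^{-1}-\tr\Omega^{*-1}|\le\kappa^2\sqrt{NT}\|\Omega-\Omega^*\|_F=o(NT)$. The incomplete group contributes at most $\kappa Nb=o(NT)$ to the trace. The information is thus $\Phi_{GLS}+o(1)$.

For the converse, take $\Omega=I_T\otimes\Sigma$, where $\lfloor N/2\rfloor$ eigenvalues of $\Sigma$ equal $\kappa$ and the rest equal $1/\kappa$. Its whole orbit satisfies the conditions of the corollary. Apply Theorem \ref{T2} and Proposition \ref{P1}(iv) along a subsequence on which $N/T$ is bounded away from zero. \hfill$\Box$

\medskip\noindent\textbf{Proof of Corollary \ref{C2}.} Add $p$ bounded rows to $\Pi(\lambda)$ that whiten the initial observations. This gives an invertible transformation of the data after which the errors are $\cN(0,I_T\otimes\Sigma)$. Stability bounds the eigenvalues of $\Pi(\lambda)\Pi(\lambda)'$ away from zero and infinity. The transformed regressors therefore satisfy Assumption \ref{aX}, with $Q$ multiplied by $T^{-1}\tr\{\Pi(\lambda)\Psi_T\Pi(\lambda)'\}+o(1)$. Theorem \ref{T2} gives the lower bound.

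By interlacing, deleting $p$ columns does not change the limiting distribution of the singular values. So Theorems \ref{T1}(i) and \ref{T3}(c) give the stated limit for the estimator computed with the true $\lambda$.

To pass to $\wh\lambda$ we use Le Cam's discretization argument. By (F1) and $\|\wh U-U\|_F=O_P(1)$, the pooled residual autocovariances are $\sqrt{NT}$-consistent, and hence so is $\wh\lambda$. With probability arbitrarily close to one, $\wh\lambda$ is then one of a bounded number of grid points. It suffices to show that using a nonrandom $\lambda^*=\lambda+O((NT)^{-1/2})$ in place of $\lambda$ changes $\sqrt{NT}(\wh\beta-\beta)$ by $o_P(1)$.

Both filtered panels satisfy Assumptions \ref{aX} and \ref{aU}, so Lemma \ref{Lexp}(iii) applies to both. Their error matrices differ by $O_P(1)$ in Frobenius norm. Their regressor loadings and normalizing constants differ by $O((NT)^{-1/2})$ in operator norm. By Lemma \ref{Lder}, the differences in $V$, $D$, $\theta_U$ and $\Phi_U$ are negligible. So is the Frobenius norm of the difference in $A'g_{\theta_U}(U)B/\sqrt{NT}$. The two leading terms are linear in the same $z_{jr}$, which are independent of $U$, so their difference has conditional variance $o_P(1)$. \hfill$\Box$

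\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Arellano, M. (1987). Computing robust standard errors for within-groups estimators. \emph{Oxford Bulletin of Economics and Statistics} 49.

Avarucci, M. and P. Zaffaroni (2019). Robust nearly-efficient estimation of large panels with factor structures. arXiv:1902.11181.

Bai, J., S. H. Choi and Y. Liao (2019). Feasible generalized least squares for panel data with cross-sectional and serial correlations. arXiv:1910.09004.

Barrios, T., R. Diamond, G. Imbens and M. Koles\'ar (2012). Clustering, spatial correlations, and randomization inference. \emph{Journal of the American Statistical Association} 107.

Beck, N. and J. Katz (1995). What to do (and not to do) with time-series cross-section data. \emph{American Political Science Review} 89.

Bellec, P. and C.-H. Zhang (2021). Second-order Stein: SURE for SURE and other applications in high-dimensional inference. \emph{Annals of Statistics} 49.

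Benaych-Georges, F. (2009). Rectangular random matrices, entropy, and Fisher's information. \emph{Journal of Operator Theory} 62. arXiv:math/0512081.

Chatterjee, S. (2006). A generalization of the Lindeberg principle. \emph{Annals of Probability} 34.

Chaudhuri, S. (2026). Targeted feasible generalized least squares. arXiv:2611.35281.

Cox, D. D. (1985). A penalty method for nonparametric estimation of the logarithmic derivative of a density function. \emph{Annals of the Institute of Statistical Mathematics} 37.

Driscoll, J. and A. Kraay (1998). Consistent covariance matrix estimation with spatially dependent panel data. \emph{Review of Economics and Statistics} 80.

Hansen, C. (2007). Generalized least squares inference in panel and multilevel models with serial correlation and fixed effects. \emph{Journal of Econometrics} 140.

Hornstein, M., R. Fan, K. Shedden and S. Zhou (2019). Joint mean and covariance estimation with unreplicated matrix-variate data. \emph{Journal of the American Statistical Association} 114.

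Hyv\"arinen, A. (2005). Estimation of non-normalized statistical models by score matching. \emph{Journal of Machine Learning Research} 6.

Jekel, D. (2020). An elementary approach to free entropy theory for convex potentials. \emph{Analysis \& PDE} 13.

Kiefer, N. (1980). Estimation of fixed effect models for time series of cross-sections with arbitrary intertemporal covariance. \emph{Journal of Econometrics} 14.

Ledoit, O. and S. P\'ech\'e (2011). Eigenvectors of some large sample covariance matrix ensembles. \emph{Probability Theory and Related Fields} 151.

Lewis, A. (1995). The convex analysis of unitarily invariant matrix functions. \emph{Journal of Convex Analysis} 2.

Maillard, A., F. Krzakala, M. M\'ezard and L. Zdeborov\'a (2022). Perturbative construction of mean-field equations in extensive-rank matrix factorization and denoising. \emph{Journal of Statistical Mechanics}.

Newey, W. (1988). Adaptive estimation of regression models via moment restrictions. \emph{Journal of Econometrics} 38.

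Parks, R. (1967). Efficient estimation of a system of regression equations when disturbances are both serially and contemporaneously correlated. \emph{Journal of the American Statistical Association} 62.

Pourkamali, F. and N. Macris (2024). Rectangular rotational invariant estimator for high-rank matrix estimation. arXiv:2403.04615.

Semerjian, G. (2024). Matrix denoising: Bayes-optimal estimators via low-degree polynomials. arXiv:2402.16719.

Stein, C. (1975). Estimation of a covariance matrix. Rietz Lecture, Institute of Mathematical Statistics.

Tan, L., K. Chiong and H. R. Moon (2018). Estimation of high-dimensional seemingly unrelated regression models. arXiv:1811.05567.

van der Vaart, A. and J. Wellner (1996). \emph{Weak Convergence and Empirical Processes}. Springer.

Voiculescu, D. (1993). The analogues of entropy and of Fisher's information measure in free probability theory, I. \emph{Communications in Mathematical Physics} 155.

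Zellner, A. (1962). An efficient method of estimating seemingly unrelated regressions and tests for aggregation bias. \emph{Journal of the American Statistical Association} 57.

\endgroup
\end{document}
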